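# Asymptotic uniformization of projective manifolds by the ball

Claude

*Autonomous unpublished manuscript*

**A.M.S. Classification 2020:** 32F45, 32Q20, 32Q30, 32E30

**Table of contents**

1. Introduction
2. Ball quotients and their Albanese maps
3. Eisenman volumes of hypersurface complements
4. Algebraic approximation by complete intersections over ball quotients
5. Equality of the Eisenman and Kähler–Einstein volumes

References

## 1. Introduction

Demailly, Lempert and Shiffman [DLS94] deduced from their approximation theorem that the Kobayashi–Royden metric of a quasi-projective manifold is the infimum of the Poincaré metrics of its algebraic curves. They also showed that the Eisenman $p$-metric is the infimum of the Eisenman volumes of the $p$-dimensional subvarieties. For $p\ge2$ this is less informative, because no uniformization theorem identifies the Eisenman volume with the Kähler–Einstein volume. They therefore asked when the two volumes agree, and whether the subvarieties on which they agree suffice to compute the infimum.

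We show that the volumes agree only on ball quotients, and that these do not suffice (Theorem 1.4). Our main result is that the density statement becomes true in every dimension once an arbitrarily small relative error in $L^1$ is allowed (Theorem 1.1). In particular, every projective manifold has branched covers whose Kähler–Einstein metrics are nearly complex hyperbolic on nearly all of their volume (Corollary 1.2).

Manifolds are assumed connected. We write $B_r$ for the ball of radius $r$ about $0$ in $\mathbb C^p$ and $\Delta_r$ for the corresponding disc in $\mathbb C$, omitting the index when $r=1$. The ball $B$ carries the metric $\omega_B=-i\partial\bar\partial\log(1-|z|^2)$. If $Y$ is a $p$-dimensional projective manifold with $K_Y$ ample, then $\omega_Y$ is its Kähler–Einstein metric [Au78], [Yau78], normalized like $\omega_B$ by
$$\operatorname{Ric}\omega_Y=-(p+1)\,\omega_Y .$$

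Let $v_0$ be the $p$-vector $\partial_{z_1}\wedge\dots\wedge\partial_{z_p}$ at $0$. The Eisenman $p$-metric [Ei70] of a manifold $Z$ is given on decomposable $p$-vectors by
$$E^p_Z(v)=\inf\{\lambda>0:\ f_*(\lambda v_0)=v\ \text{ for some holomorphic } f:B\to Z\}.$$
Suppose $\dim Y=p$. We identify volume forms with squared norms on $\Lambda^pT_Y$, so that $\omega_B^p$ gives $v_0$ norm one. The *Eisenman volume* $\Psi_Y$ is the form corresponding to $E^p_Y$, and $|v|_Y$ denotes the norm corresponding to $\omega_Y^p$. The Schwarz lemma for volume forms gives $\Psi_Y\ge\omega_Y^p$.

**Theorem 1.1.** *Let $Z$ be a projective manifold of dimension $N$, let $D\subsetneq Z$ be an algebraic subset (possibly empty), and let $1\le p\le N$. Let $f:B\to Z$ be holomorphic and let $k\ge1$. Then there are $p$-dimensional projective manifolds $Y_\nu$ with ample canonical bundle, finite morphisms $F_\nu:Y_\nu\to Z$ with $F_\nu(Y_\nu)\not\subset D$, and holomorphic embeddings $j_\nu:B_{r_\nu}\to Y_\nu$ with $r_\nu\to1$, such that:*

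(i) *The maps $F_\nu\circ j_\nu$ converge to $f$ locally uniformly and have the same $k$-jet as $f$ at $0$. They omit $D$ if $f$ does.*

(ii) *$j_\nu^*\omega_{Y_\nu}\to\omega_B$ in $C^\infty_{\rm loc}(B)$.*

(iii) *With $Y_\nu^\circ=Y_\nu\setminus F_\nu^{-1}(D)$, we have*
$$\int_{Y_\nu^\circ}\Psi_{Y_\nu^\circ}\ \Big/\int_{Y_\nu}\omega_{Y_\nu}^p\ \longrightarrow\ 1 .$$

(iv) *The $Y_\nu$ converge to $B$ in the sense of Benjamini–Schramm. That is, for all $r<1$, $l\in\mathbb N$ and $\varepsilon>0$, the centers of the holomorphic embeddings $j:B_r\to Y_\nu$ with $\|j^*\omega_{Y_\nu}-\omega_B\|_{C^l}<\varepsilon$ fill a proportion of the volume tending to $1$.*

(v) *For each Chern number $c_I$, the ratio $c_I(Y_\nu)/c_1^p(Y_\nu)$ tends to $c_I(\mathbb P^p)/c_1^p(\mathbb P^p)$.*

*Moreover, if $p<N$, then $F_\nu$ is birational onto its image.*

Since $\omega_{Y_\nu}^p\le\Psi_{Y_\nu}\le\Psi_{Y_\nu^\circ}$, property (iii) says that these three forms agree asymptotically in $L^1$. Taking $p=N$ and $D=\emptyset$, we obtain a substitute for the uniformization theorem.

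**Corollary 1.2.** *Every projective manifold of dimension $p$ has smooth finite branched covers $Y_\nu$, with ample canonical bundle, whose Kähler–Einstein metrics converge to the ball in the sense of Benjamini–Schramm. The ratio of their total Eisenman and Kähler–Einstein volumes tends to $1$. For $p\ge2$, the ratio $c_2c_1^{p-2}/c_1^p$ tends to the Miyaoka–Yau bound $p/(2p+2)$.*

For $p<N$, the manifold $Y_\nu^\circ$ is the normalization of a closed subvariety of $Z\setminus D$. Every quasi-projective manifold has the form $Z\setminus D$, so we get the following form of the density statement proposed in [DLS94].

**Corollary 1.3.** *Let $p<N$, and let $v\ne0$ be a decomposable $p$-vector on $Z\setminus D$. There are $Y_\nu$ and $F_\nu$ as above satisfying* (iii)–(v), *and $p$-vectors $v_\nu$ on $Y_\nu^\circ$ with $F_{\nu*}v_\nu=v$, such that*
$$E^p_{Z\setminus D}(v)=\lim E^p_{Y_\nu^\circ}(v_\nu)=\lim |v_\nu|_{Y_\nu}.$$

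*Proof (assuming Theorem 1.1).* Given $\varepsilon>0$, choose $f:B\to Z\setminus D$ with $f_*(\lambda v_0)=v$ and $\lambda<E^p_{Z\setminus D}(v)+\varepsilon$. Apply the theorem with $k=1$, and put $v_\nu=j_{\nu*}(\lambda v_0)$. By (i), we have $F_{\nu*}v_\nu=v$ and
$$E^p_{Z\setminus D}(v)\le E^p_{Y_\nu^\circ}(v_\nu)\le r_\nu^{-p}\lambda .$$
By (ii), $|v_\nu|_{Y_\nu}\to\lambda$. Now let $\varepsilon\to0$ and take a diagonal sequence. ∎

For $p\ge2$ the error cannot be removed.

**Theorem 1.4.** (i) *Let $Y$ be a $p$-dimensional projective manifold with $K_Y$ ample. If $\Psi_Y=\omega_Y^p$ at one point, then $Y$ is a ball quotient. On a ball quotient, equality holds everywhere.*

(ii) *For all but countably many compact curves $C$ of genus at least $2$, every holomorphic map to $C$ from a compact ball quotient of dimension $p\ge2$ is constant. The same holds for maps from compact Kähler manifolds whose curvature tensor is everywhere sufficiently close to that of $\omega_B$.*

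Thus for $Z=C^N$ the exact infimum proposed in [DLS94] would run over the empty set, and the exceptional set in Theorem 1.1(iv) is unavoidable.

The closest earlier results concern Chern numbers of surfaces. Roulleau and Urzúa [RU15] found simply connected surfaces with $c_1^2/c_2$ arbitrarily close to $3$. Troncoso and Urzúa [TU23] realized all projective fundamental groups by cutting the product of such a surface and a given one by two divisors. For $p=2$, the assertion on Chern numbers in Corollary 1.2 is essentially theirs. We use the same type of construction, but do not control the fundamental group. Fiber products with ball quotients also occur in the work of Buonerba and Bogomolov [BB17] on classes of varieties that dominate all others.

Our $Y_\nu$ are complete intersections in $M_m\times Z$. Here $M_m$ is obtained from a ball quotient by pulling back multiplication by $m$ on an abelian variety, a device familiar from Pardini's proof of the Severi inequality [Pa05]. This makes the branch locus of $Y_\nu\to M_m$ very sparse. Hecke translates of holomorphic one-forms supply approximate coordinates on a large ball, and so we can still prescribe $F_\nu$ there.

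Sparseness alone does not give (iii). Near the branch locus the geometry of $Y_\nu$ may degenerate, and the Eisenman volume is in general not governed by the canonical bundle: Wu and Zhou [WZ26] have shown that it can be generically positive in Kodaira dimension zero. We obtain the required uniform bound in Section 3 from Bers' simultaneous uniformization.

## 2. Ball quotients and their Albanese maps

Let $G=\operatorname{Aut}(B)$. By a theorem of Kazhdan ([Ka77]; see also [BW00, Ch. VIII]), $G$ contains a torsion-free cocompact arithmetic lattice $\Gamma_0$ with $b_1(B/\Gamma_0)>0$. Since $\Gamma_0$ is arithmetic, its commensurator is dense in $G$. The use of the commensurator to produce independent one-forms is standard; see [Cl92], and [LP24] for immersive Albanese maps. We need the following refinement.

**Lemma 2.1.** *Let $r<1$ and $R,\eta>0$. There exist a compact ball quotient $M=B/\Gamma$, an abelian variety $A=\mathbb C^q/\Lambda$, a holomorphic map $\alpha:B\to\mathbb C^q$ with $\alpha(0)=0$ inducing $a:M\to A$, and a linear map $\ell:\mathbb C^q\to\mathbb C^p$, such that:*

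(i) *$a$ is an immersion, and $a^{-1}(a(y))=\{y\}$ for all $y$ outside an algebraic subset that does not contain the class of $0$;*

(ii) *$\alpha$ is injective on every geodesic ball of radius $R$;*

(iii) *$|\ell\circ\alpha(z)-z|<\eta$ on $\overline B_r$.*

*Proof.* There is a nonconstant $u\in\mathcal O(B)$ whose differential is $\Gamma_0$-invariant. Let $V$ be the span of the constants and of the functions $u\circ\gamma$, for $\gamma$ in the commensurator. The closure $\overline V$ in $\mathcal O(B)$ is $G$-invariant, so it contains a function $g$ with $dg_0\neq0$. It then contains the linear part
$$\frac1{2\pi}\int_0^{2\pi}e^{-i\theta}g(e^{i\theta}z)\,d\theta$$
of $g$, and by unitary invariance it contains all linear forms.

Choose $r<r'<1$ so that $B_{r'}$ contains the $R$-neighborhood of a compact fundamental set of $\Gamma_0$. Choose $h\in V^p$ with $h(0)=0$, so close to the identity that it embeds $B_{r'}$ and satisfies $|h(z)-z|<\eta/2$ there. Its differential is invariant under a normal subgroup $\Gamma_1\subset\Gamma_0$ of finite index.

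Let $A$ be the Albanese variety of $B/\Gamma_1$, and let $\alpha$ be the lifted Albanese map based at $0$. For $\gamma\in\Gamma_0$, the differential of $h\circ\gamma$ is $\Gamma_1$-invariant, so $h\circ\gamma$ is an affine function of $\alpha$. In particular $h=\ell\circ\alpha$ with $\ell$ linear, and $\alpha$ embeds each $\gamma^{-1}(B_{r'})$. Hence $\alpha$ is an immersion satisfying (ii) and (iii).

Put
$$\Gamma=\{\gamma\in G:\ \alpha\circ\gamma-\alpha\text{ is a constant in }\Lambda\}\supset\Gamma_1 .$$
If $\gamma\in\Gamma$ is near the identity or has a fixed point, then this constant vanishes, and $\gamma=\mathrm{id}$ by the local injectivity of $\alpha$. So $M=B/\Gamma$ is a compact manifold and $a:M\to A$ is an immersion.

Both projections $M\times_AM\to M$ are local embeddings. A $p$-dimensional component of $M\times_AM$ is therefore an unramified covering of $M$ in two ways. The two resulting identifications of its universal cover with $B$ differ by an element of $\Gamma$, so the component is the diagonal. The other components project into a proper algebraic subset of $M$.

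Finally, choose $\gamma\in G$ near the identity such that the class of $\gamma(0)$ avoids this subset. Replacing $\alpha$ by $\alpha\circ\gamma-\alpha(\gamma(0))$ and $\Gamma$ by $\gamma^{-1}\Gamma\gamma$, we obtain (i) and keep (ii) and (iii). ∎

For $m\ge1$, set
$$\Gamma_m=\{\gamma\in\Gamma:\ \alpha\circ\gamma-\alpha\in m\Lambda\},\qquad M_m=B/\Gamma_m .$$
Let $\pi_m:M_m\to M$ be the covering map and $d_m$ its degree. The map $\alpha/m$ induces $a_m:M_m\to A$.

**Lemma 2.2.** *The map $a_m$ has property* (i) *of Lemma 2.1. For large $m$, the projection $B\to M_m$ is injective on every geodesic ball of radius $R$. For each line bundle $L$ on $A$,*
$$c_1(a_m^*L)=m^{-2}\,\pi_m^*c_1(a^*L)\quad\text{in }H^2(M_m,\mathbb R).\tag{2.1}$$

*Proof.* Suppose that $\alpha(z')-\alpha(z)\in m\Lambda$ and that the class of $z$ avoids the exceptional subset of $M$. Then $z'=\gamma z$ with $\gamma\in\Gamma$, and necessarily $\gamma\in\Gamma_m$. This proves the first claim.

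Since $d\alpha$ is $\Gamma$-invariant, the image of any $R$-ball under $\alpha/m$ has diameter $O(1/m)$. For large $m$ this image injects into $A$, and the second claim follows from Lemma 2.1(ii).

Lastly, $a\circ\pi_m=m\,a_m$, and multiplication by $m$ acts on $H^2(A,\mathbb R)$ by $m^2$. ∎

## 3. Eisenman volumes of hypersurface complements

Recall that $\Psi$ is upper semicontinuous, is decreased by equidimensional holomorphic maps, and is preserved by unramified coverings. Our aim is to bound its integral on hypersurface complements, uniformly as the hypersurface degenerates. The use of Bers' theorem on iterated fibrations comes from Griffiths [Gr71]. Related parametrizations in families are constructed in [BN19].

**Lemma 3.1.** *Let $V\subset\mathbb C^{p-1}$ be open, and let $P(z',w)$ be a monic polynomial in $w$ with coefficients in $\mathcal O(V)$. Assume that its roots lie in $\Delta$ and that the number of distinct roots is independent of $z'$. Put*
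$$\Omega=\{(z',w)\in V\times\Delta_2:\ P\ne0\},\qquad S_{z'}=\{w\in\mathbb C\setminus\{2,3\}:\ P(z',w)\neq0\}.$$
*Then $\Psi_\Omega\le C_p\,\Psi_V\wedge\Psi_{S_{z'}}$ at all points of $\Omega$ with $|w|<1$, where $C_p$ depends only on $p$. (For $p=1$, $V$ is a point and $\Psi_V=1$.)*

*Proof.* Fix such a point $(z',w)$. Let $g$ be a holomorphic map from the unit ball of $\mathbb C^{p-1}$ to $V$ with $g(0)=z'$. Let $\chi:\Delta\to S_{z'}$ be a universal covering with $\chi(0)=w$. The distinct roots over $g(\zeta)$ are holomorphic functions of $\zeta$. Hence the family $S_{g(\zeta)}$ is induced by a holomorphic map $\tau$ to the Teichmüller space $\mathcal T$ of $S_{z'}$, which sends $0$ to the base point.

For a Beltrami coefficient $\mu$ on $S_{z'}$, let $W^\mu$ be the quasiconformal homeomorphism of $\mathbb C$ with coefficient $\chi^*\mu$ on $\Delta$ and $0$ outside, normalized by $W^\mu(\lambda)=\lambda+O(1/\lambda)$ at infinity. By Bers' theorem [Be73], the domains $W^\mu(\Delta)$ form an open subset of $\mathcal T\times\mathbb C$. This set maps holomorphically over $\mathcal T$ to the universal family, and over the base point the map is $\chi$.

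By compactness of normalized quasiconformal maps, $W^\mu(\Delta)\supset\Delta_{1/2}$ whenever $\|\mu\|_\infty$ is smaller than an absolute constant. By the Schwarz lemma for the Bers embedding and the Ahlfors–Weill theorem (see [Na88]), $\tau(\zeta)$ has a representative with $\|\mu\|_\infty\le3|\zeta|$ when $|\zeta|<1/3$.

We thus obtain a holomorphic function $\Phi(\zeta,\lambda)$, on a ball of absolute radius about the origin, with
$$\Phi(\zeta,\lambda)\in S_{g(\zeta)},\qquad \Phi(0,\lambda)=\chi(\lambda).$$
It omits $2$ and $3$, and $|\Phi(0,0)|<1$. By Montel's theorem, $|\Phi|<2$ on $B_c$ for some $c>0$ depending only on $p$. The map
$$(\zeta,\lambda)\longmapsto\bigl(g(c\zeta),\Phi(c\zeta,c\lambda)\bigr)$$
sends $B$ to $\Omega$, with Jacobian $c^p\chi'(0)\det g'(0)$ at the origin. Optimizing over $g$ proves the lemma. ∎

**Proposition 3.2.** *Let $U\subset\mathbb C^p$ be a domain, $T$ a complex manifold, and $\theta\in\mathcal O(U\times T)$. Given compact sets $K\subset U$ and $T_0\subset T$, there is a constant $C$ such that*
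$$\int_{K\setminus\theta_t^{-1}(0)}\Psi_{U\setminus\theta_t^{-1}(0)}\le C$$
*for all $t\in T_0$ for which $\theta_t=\theta(\cdot,t)$ is not identically zero.*

*Proof.* We use induction on $p$, the case $p=0$ being trivial. We may assume $\theta\not\equiv0$, and it suffices to work near a point $(z_0,t_0)$.

We first reduce to the case $\theta_{t_0}\not\equiv0$. The Taylor coefficients of $\theta_t$ at $z_0$ generate a nonzero coherent ideal on $T$. By Hironaka's theorem [Hi64], a neighborhood of $t_0$ has a smooth proper modification on which this ideal is locally generated by a monomial. Since $U$ is connected, the pullback of $\theta$ is divisible by that monomial. The Taylor coefficients of the quotient generate the unit ideal, so the quotient vanishes identically for no value of the parameter. It has the same zeros as $\theta_t$ whenever $\theta_t\not\equiv0$. The modification is proper and surjective, so the reduction follows by compactness.

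We now apply the Weierstrass preparation theorem. After an affine change of coordinates, we have $z_0=0$, and $\theta$ is a unit times a monic polynomial $P(z',w,t)$ on a connected neighborhood $U'\times\Delta_2\times T_1$. We may assume that its roots $w_1,\dots,w_d$ lie in $\Delta$, and that $d\geq1$, since otherwise there is nothing to prove. The functions
$$\delta_j(z',t)=\sum_{|I|=j}\ \prod_{b<c\text{ in }I}(w_b-w_c)^2,\qquad1\le j\le d,$$
are holomorphic. At a point with exactly $n$ distinct roots, we have $\delta_n\ne0$ and $\delta_j=0$ for $j>n$.

For a given $t$, let $n$ be the largest number of distinct roots over $U'$. This number is attained precisely on $V_t=\{\delta_n(\cdot,t)\neq0\}$, a set of full measure. We apply Lemma 3.1 over $V_t$. By the Gauss–Bonnet formula, $\int\Psi_{S_{z'}}$ is a fixed multiple of $n+1\le d+1$. Thus, for a compact neighborhood $K'$ of $0$ in $U'$,
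$$\int_{(K'\times\Delta)\setminus\theta_t^{-1}(0)}\Psi_{U\setminus\theta_t^{-1}(0)}\le C'\int_{K'\cap V_t}\Psi_{V_t}.$$
The induction hypothesis for $\delta_1,\dots,\delta_d$ bounds the right side for $t$ near $t_0$. ∎

We return to the manifolds $M_m$ of Section 2, and write $\operatorname{vol}(M_m)=\int\omega_{M_m}^p$.

**Proposition 3.3.** *Fix a line bundle $L$ on $A$. For $\sigma\in H^0(A,L)$ with $a_m^*\sigma\not\equiv0$, let $\Theta\subset M_m$ be the zero set of $a_m^*\sigma$. The following hold as $m\to\infty$, uniformly in $\sigma$.*

(i) *For each $\rho>0$, the $\rho$-neighborhood of $\Theta$ has volume $O(m^{-2})\operatorname{vol}(M_m)$.*

(ii) $\displaystyle\int_{M_m\setminus\Theta}\Psi_{M_m\setminus\Theta}\le(1+o(1))\operatorname{vol}(M_m)$.

*Proof.* Cover $M$ by finitely many closed geodesic balls $K_i$, each contained in an embedded open ball $U_i$, and identify $U_i$ with one of its lifts to $B$. Call the lifts of the $K_i$ to $M_m$ *tiles*. On a lift of $U_i$ we have $a_m(z)=b+\alpha(z)/m$, where $b$ can be taken in a fixed compact subset of $\mathbb C^q$.

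Trivializing $L$ over $\mathbb C^q$, we regard $\sigma$ as an entire function, and we normalize $\|\sigma\|=1$. Apply Proposition 3.2 to
$$\theta(z;b,\epsilon,\sigma)=\sigma\bigl(b+\epsilon\,\alpha(z)\bigr),\qquad|\epsilon|\le1 .$$
It shows that the integral of $\Psi_{M_m\setminus\Theta}$ over any tile is at most a constant independent of $m$ and $\sigma$.

By (2.1), the $(2p-2)$-dimensional volume of $\Theta$ is $O(m^{-2}d_m)$. Let $\delta>0$ be smaller than the injectivity radius of $M$. By Lelong's inequality, a $\delta$-ball centered on $\Theta$ contains a definite amount of this volume. So a maximal $2\delta$-separated subset of $\Theta$ has $O(m^{-2}d_m)$ points. A ball of radius $\rho+2\delta$ meets a bounded number of tiles, as one sees in the universal cover. Hence only $O(m^{-2}d_m)$ tiles meet the $\rho$-neighborhood of $\Theta$, which gives (i).

Let $B_r$ be the ball of geodesic radius $\rho$. A point outside this neighborhood is the center of a local isometry $B_r\to M_m\setminus\Theta$, so $\Psi_{M_m\setminus\Theta}\le r^{-2p}\omega_{M_m}^p$ there. Therefore
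$$\int\Psi_{M_m\setminus\Theta}\le\bigl(r^{-2p}+C_\rho\,m^{-2}\bigr)\operatorname{vol}(M_m).$$
Letting $m\to\infty$ and then $\rho\to\infty$ gives (ii). ∎

## 4. Algebraic approximation by complete intersections over ball quotients

We now prove Theorem 1.1. Fix a very ample line bundle $H$ on $Z$.

We use the following case of [DLS94, Theorem 4.1]. Let $g:B\to X$ be a holomorphic embedding into a projective manifold of dimension greater than $p$, and let $L$ be ample on $X$. Then on each smaller ball, $g$ is a uniform limit of embeddings that have the same $k$-jet at $0$ and omit the zero set of a section of some positive power of $L$. The required triviality of $g^*L$ is automatic on the ball.

**Lemma 4.1.** *Let $r<1$. There are holomorphic maps $\tilde f:B_r\to Z$, arbitrarily close to $f$ and with the same $k$-jet at $0$, with the following property. For arbitrarily large $e$, there are*
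$$P_1,\dots,P_N\in\mathbb C[x_1,\dots,x_p]\otimes H^0(Z,H^e)$$
*that vanish on the graph of $\tilde f$, and whose differentials in the direction of $Z$ are independent at each point of this graph.*

*Proof.* Apply the result just quoted to $x\mapsto(x,f(x))\in\mathbb P^p\times Z$, with $L=\mathcal O(1)\boxtimes H$. The first component of the approximating map is close to the identity and has the same $k$-jet. After reparametrization we get $f_1:B_{r'}\to Z$, with $r'>r$, close to $f$ and with the same $k$-jet. Its graph omits the zeros of some $h\in H^0(L^\mu)$.

The manifold $V=\{h\ne0\}\subset\mathbb C^p\times Z$ is affine. Its regular functions are the quotients $P/h^n$ with $P\in\mathbb C[x]\otimes H^0(Z,H^{\mu n})$. The graph of $f_1$ is a closed submanifold of the Runge domain $V\cap(B_{r'}\times Z)$, and its conormal bundle is trivial by Grauert's theorem. By Cartan's Theorem B, there are $N$ holomorphic functions on this domain that vanish on the graph and have independent differentials along it.

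Approximate these functions by regular functions $P_i/h^n$ with the same $k$-jets at $(0,f(0))$. The implicit function theorem gives $\tilde f$. Multiplying the $P_i$ by a power of $h$ makes $e$ as large as we wish. ∎

Fix $r<r_1<r_2<1$. Choose $\tilde f$ and $P=(P_1,\dots,P_N)$ as in Lemma 4.1 on $B_{r_2}$, with $e\ge N+k+1$ and $K_Z\otimes H^{Ne}$ ample. Choose $\eta>0$ so small that every holomorphic map $x$ with $|x-\mathrm{id}|<2\eta$ on $B_{r_2}$ is injective on $B_{r_1}$ and satisfies
$$B_r\subset x(B_{r_1})\Subset B_{r_2}.$$
Apply Lemma 2.1 with the data $r_2,R,\eta$, where $R$ is the geodesic radius of $B_{r_1}$.

Let $L$ be very ample on $A$. Choose sections $\sigma_0,\dots,\sigma_p$ with $\sigma_0(0)\neq0$, such that $\xi=(\sigma_1/\sigma_0,\dots,\sigma_p/\sigma_0)$ satisfies $\xi(0)=0$ and $d\xi_0=\ell$. Then
$$x_m(z):=m\,\xi\bigl(\alpha(z)/m\bigr)\longrightarrow\ell\circ\alpha(z)$$
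locally uniformly on $B$. So $x_m(0)=0$, and $|x_m-\mathrm{id}|<2\eta$ on $B_{r_2}$ for large $m$.

Fix $n\ge\max(\deg_xP,\ N+k+1)$, and put
$$\mathcal L=L^n\boxtimes H^e,\qquad S=H^0(A\times Z,\mathcal L)^{\oplus N},\qquad s^{(m)}=\sigma_0^n\,P(m\xi,\cdot)\in S.$$
It is essential that $\mathcal L$ and $S$ do not depend on $m$. Let $S_0\subset S$ consist of the elements with zero $k$-jet at $o=(0,f(0))$. For $s\in S$, define
$$Y_s=\{(y,w)\in M_m\times Z:\ s(a_m(y),w)=0\},$$
with projections $\pi:Y_s\to M_m$ and $F:Y_s\to Z$. Finally, let $d=e^Nc_1(H)^N$.

**Lemma 4.2.** *For large $m$ and general $s\in s^{(m)}+S_0$, the following hold.*

(i) *$Y_s$ is a connected manifold of dimension $p$ with ample canonical bundle.*

(ii) *For general $y\in M_m$, the section $s(a_m(y),\cdot)$ has exactly $d$ zeros. They are all transversal and lie outside $D$.*

(iii) *$F$ is finite, and it is birational onto its image if $p<N$.*

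*Proof.* Elements of $S_0$ take arbitrary values at any $l\le N+1$ distinct points other than $o$. To see this, take a section of $L\boxtimes H$ vanishing at $o$ and at none of the points, and raise it to the power $k+1$. The remaining factor of $\mathcal L$ is $(L\boxtimes H)^N$ times a globally generated bundle, and it separates $N+1$ points.

(i) By Lemma 2.2, a single point of $M_m\times Z$ lies over $o$. Away from it, $Y_s$ is cut out transversally by Bertini's theorem. At that point it is cut out transversally because $s$ has the $1$-jet of $s^{(m)}$. Since $a_m$ is finite, the pullback of $\mathcal L$ is ample, so $Y_s$ is connected. By adjunction, $K_{Y_s}$ is the restriction of the ample bundle
$$(K_{M_m}\otimes a_m^*L^{Nn})\boxtimes(K_Z\otimes H^{Ne}).$$

(ii) Bertini's theorem gives this for one fixed $y$ with $a_m(y)\ne0$, and the condition is Zariski open in $y$.

(iii) Consider the tuples $(y_1,\dots,y_l,w)$ such that all $(y_i,w)$ lie in $Y_s$ and the points $(a_m(y_i),w)$ are distinct from each other and from $o$. For $l\le N+1$, each such tuple imposes $lN$ independent conditions on $s$. For general $s$, they therefore form a set of dimension at most
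$$lp+N-lN .$$
For $l=N+1$ this is at most $N$. A positive-dimensional fiber of $F$ would give a set of dimension at least $N+1$, so $F$ is finite.

For $l=2$ and $p<N$, the dimension is less than $p$. Moreover $a_m^{-1}(a_m(y))=\{y\}$ for general $y$. Hence a general point of $Y_s$ is alone in its fiber of $F$. ∎

The next lemma converts estimates on volume forms into estimates on metrics.

**Lemma 4.3.** *Let $r_\nu\to1$, and let $\omega_\nu$ be Kähler metrics on $B_{r_\nu}$ with $\operatorname{Ric}\omega_\nu=-(p+1)\omega_\nu$ and $\omega_\nu^p\ge\omega_B^p$. Then $\omega_\nu\to\omega_B$ in $C^\infty_{\rm loc}(B)$.*

*Proof.* By the Schwarz lemma, $\omega_\nu^p$ is at most the complete Kähler–Einstein volume form of $B_{r_\nu}$. Thus $\varphi_\nu=\log(\omega_\nu^p/\omega_B^p)$ tends to $0$ locally uniformly. The Einstein equations give
$$\omega_\nu=\omega_B+\tfrac1{p+1}i\partial\bar\partial\varphi_\nu,\qquad\bigl(\omega_B+\tfrac1{p+1}i\partial\bar\partial\varphi_\nu\bigr)^p=e^{\varphi_\nu}\omega_B^p .$$
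Extend the determinant by zero outside the cone of semipositive Hermitian matrices. The second equation is then degenerate elliptic. It has the solution $0$, and it is smooth and uniformly elliptic near the zero $2$-jet.

For such equations, Savin's theorem [Sa07, Theorem 1.1] states that solutions with sufficiently small supremum norm have small interior $C^{2,\beta}$ norm, for $0<\beta<1$. The Schauder estimates then give $\varphi_\nu\to0$ in $C^\infty_{\rm loc}$. ∎

*Proof of Theorem 1.1.* For large $m$, choose $s$ as in Lemma 4.2 and very close to $s^{(m)}$. Write $Y=Y_s$ and $Y^\circ=Y\setminus F^{-1}(D)$. At a maximum point of $\pi^*\omega_{M_m}^p/\omega_Y^p$, the Einstein equations give $\pi^*\omega_{M_m}\le\omega_Y$. Hence
$$\pi^*\omega_{M_m}^p\le\omega_Y^p\quad\text{on }Y.\tag{4.1}$$

*The total volume.* Let $\Sigma\subset A\times S$ be the algebraic set of pairs $(b,s)$ for which $s(b,\cdot)$ has a zero that is not transversal or that lies in $D$. It is cut out by finitely many polynomial maps $Q_i:S\to H^0(A,L^{n'})$, where $n'$ is independent of $m$. By Lemma 4.2(ii), one of the sections $a_m^*Q_i(s)$ is not identically zero. Let $\Theta$ be its zero set.

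Over $M_m\setminus\Theta$, the map $\pi$ is an unramified covering of degree $d$ whose total space lies in $Y^\circ$. By (4.1) and Proposition 3.3(ii),
$$d\operatorname{vol}(M_m)\le\int_Y\omega_Y^p\le\int_{Y^\circ}\Psi_{Y^\circ}\le d\int_{M_m\setminus\Theta}\Psi_{M_m\setminus\Theta}\le(1+o(1))\,d\operatorname{vol}(M_m)\tag{4.2}$$
as $m\to\infty$.

*Typical points.* Let $Y'\subset Y$ be the set of points whose image in $M_m$ is at distance greater than $R$ from $\Theta$. By (4.1) and Proposition 3.3(i), its volume is at least $(1-o(1))\,d\operatorname{vol}(M_m)$. By (4.2), it therefore fills a proportion $1-o(1)$ of $Y$.

For $y\in Y'$, Lemma 2.2 gives a holomorphic isometric embedding $B_{r_1}\to M_m\setminus\Theta$ centered at $\pi(y)$. It lifts to an embedding $j:B_{r_1}\to Y$ centered at $y$, and (4.1) gives
$$j^*\omega_Y^p\ge\omega_B^p.\tag{4.3}$$

*The prescribed map.* The section $s^{(m)}$ vanishes on the graph of $\tilde f\circ x_m$ over $\overline B_{r_1}$, transversally in the direction of $Z$. Since $s$ is close to $s^{(m)}$, the manifold $Y$ contains the graph of a nearby map $f_s:B_{r_1}\to Z$. Since $s-s^{(m)}\in S_0$, this map has the same $k$-jet at $0$ as $\tilde f\circ x_m$.

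The embedding $j_s(z)=([z],f_s(z))$ also satisfies (4.3). On $B_r$, the map
$$F\circ j_s\circ x_m^{-1}=f_s\circ x_m^{-1}$$
has the $k$-jet of $f$ and is as close to $\tilde f$ as we wish. It omits $D$ if $f$ does and the approximations are close enough.

*Chern numbers.* By (2.1), the pullback of $c_1(\mathcal L)$ to $M_m\times Z$ is
$$\kappa=n\,m^{-2}\pi_m^*c_1(a^*L)+e\,c_1(H).$$
We have $[Y]=\kappa^N$, and $c(Y)$ is the restriction of $\pi_m^*c(M)\,c(Z)\,(1+\kappa)^{-N}$. So $c_I(Y)/d_m$ is a polynomial in $m^{-2}$. Its constant term is $d\,c_I(M)$, because $c_1(H)^N$ annihilates every class of positive degree on $Z$. Hence the Chern ratios of $Y$ tend to those of $M$. These are the ratios of $\mathbb P^p$, by Hirzebruch's proportionality theorem.

*Conclusion.* Carry out the construction for a sequence $r=r_\nu\to1$, with $\eta\to0$ and with the approximation errors tending to $0$. At each stage take $m$ so large that the errors in (4.2), in the proportion of $Y'$, and in the Chern ratios are less than $1/\nu$. Put $Y_\nu=Y$, $F_\nu=F$ and $j_\nu=j_s\circ x_m^{-1}$.

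Then (i), (iii) and (v) hold. Since the maps $x_m$ tend to the identity, (ii) follows from (4.3) and Lemma 4.3. That lemma applies to every sequence of embeddings satisfying (4.3), so the convergence is uniform over the centers $y\in Y'$. This gives (iv). The remaining assertions are contained in Lemma 4.2. ∎

## 5. Equality of the Eisenman and Kähler–Einstein volumes

If $Y$ is Kobayashi hyperbolic, extremal maps exist, and Theorem 1.4(i) is the classical equality case of the Schwarz lemma. In general the maps $B\to Y$ do not form a normal family. We show instead that almost extremal maps are almost isometric in $L^1$.

*Proof of Theorem 1.4(i).* If $Y$ is a ball quotient, its covering maps give $\Psi_Y\le\omega_Y^p$, and hence equality.

Conversely, suppose that equality holds at one point. Then there are holomorphic maps $g_\nu:B\to Y$ such that
$$\varphi_\nu=\log\bigl(g_\nu^*\omega_Y^p/\omega_B^p\bigr)\le0,\qquad\varphi_\nu(0)\to0 .$$
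Let $\lambda_1,\dots,\lambda_p$ be the eigenvalues of $g_\nu^*\omega_Y$ with respect to $\omega_B$, so that $\varphi_\nu=\sum\log\lambda_i$. Put $Q_\nu=\sum(\lambda_i-1-\log\lambda_i)\ge0$. The Einstein equations and the Poincaré–Lelong formula give, in the sense of distributions,
$$\operatorname{tr}_{\omega_B}i\partial\bar\partial\varphi_\nu\ \ge\ (p+1)\sum(\lambda_i-1)=(p+1)(\varphi_\nu+Q_\nu).\tag{5.1}$$

Let $\psi_\nu(t)\ge0$ be the mean of $-\varphi_\nu$ on the geodesic sphere of radius $t$ about $0$. The areas of these spheres increase with $t$. Green's formula and (5.1) therefore yield
$$\psi_\nu(t)\le\psi_\nu(0)+C\int_0^t\!\int_0^{t'}\psi_\nu(t'')\,dt''\,dt' .$$
By Gronwall's lemma, $\varphi_\nu\to0$ in $L^1_{\rm loc}$. Testing (5.1) against a cutoff function, we find that $Q_\nu\to0$ in $L^1_{\rm loc}$. Since $|\lambda_i-1|\le C(Q_\nu+Q_\nu^{1/2})$, it follows that
$$g_\nu^*\omega_Y\to\omega_B\quad\text{in }L^1_{\rm loc}.\tag{5.2}$$

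Embed $Y$ smoothly in a Euclidean space. Then $|dg_\nu|^2\le C\sum\lambda_i$, so these functions are locally equi-integrable by (5.2). A subsequence of the $g_\nu$ converges, almost everywhere and weakly in $W^{1,2}_{\rm loc}$, to a map $g:B\to Y$. By lower semicontinuity, $|dg|$ is bounded. The Cauchy–Riemann equations pass to the limit, so $g$ is holomorphic.

For two components of $g_\nu$, the forms $dg_\nu^b\wedge dg_\nu^c=d(g_\nu^b\,dg_\nu^c)$ converge to $dg^b\wedge dg^c$ as distributions. By equi-integrability they converge weakly in $L^1_{\rm loc}$. Now $g_\nu^*\omega_Y$ is a combination of these forms, with coefficients that converge boundedly almost everywhere. Thus $g_\nu^*\omega_Y\to g^*\omega_Y$ weakly, and (5.2) gives $g^*\omega_Y=\omega_B$. A local isometry from a complete manifold is a covering, so $Y$ is a ball quotient. ∎

*Proof of Theorem 1.4(ii).* The cotangent bundle of $(B,\omega_B)$ is Nakano positive, and this is an open condition on the curvature tensor. Let $Y$ be any compact manifold of dimension $p\ge2$ with Nakano positive cotangent bundle. Then $K_Y$ is ample. As in [CV60], Serre duality and Nakano's vanishing theorem give
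$$H^1(Y,T_Y)^*=H^{p-1}(Y,K_Y\otimes T_Y^*)=0 .$$

Every projective manifold is a fiber of one of countably many smooth algebraic families. Since $H^1(Y,T_Y)=0$, the fibers isomorphic to $Y$ form an open subset of each base. So there are only countably many such $Y$.

If $Y$ maps onto a curve $C$, then $\operatorname{Jac}(C)$ is a quotient of $\operatorname{Alb}(Y)$. An abelian variety has countably many quotients, each with countably many polarizations. By Torelli's theorem, only countably many curves $C$ occur. ∎

**Problem 5.1.** The obstruction in Theorem 1.4(ii) comes from transcendental moduli. Is every projective manifold defined over $\overline{\mathbb Q}$ dominated by a compact ball quotient of the same dimension? Our construction makes the branch locus over $M_m$ sparse but does not remove it, and so does not decide this question.
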